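\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\e{\epsilon}
\def\E{\mathbb E}
\def\F{\mathbb F}
\def\m{\mathfrak m}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\cH{\mathcal H}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Div}{Div}
\title[A polynomial inverse theorem in every characteristic]{A polynomial inverse theorem for the uniformity norms over finite fields of every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove the polynomial inverse conjecture for the Gowers norms on $\F_p^n$, for every prime and in every degree. That is, if $f:\F_p^n\to\mathbb C$ satisfies $\|f\|_\infty\le1$ and $\|f\|_{U^{k+1}}\ge c$, then $f$ has correlation at least $(c/2)^{C}$ with a (possibly non-classical) polynomial phase of degree at most $k$, where $C$ depends on $p$ and $k$ only. Polynomial bounds were known up to the $U^4$ norm. Over $\F_2$, no explicit bound was known beyond the $U^6$ norm.
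\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime and let $V=\F_p^n$. For $f:V\to\mathbb C$ put $\partial_hf(x)=f(x+h)\overline{f(x)}$. The uniformity norms of Gowers \cite{Gow} are defined by
\[\|f\|_{U^k}^{2^k}=\E_{x,h_1,\dots,h_k}\partial_{h_1}\cdots\partial_{h_k}f(x).\]
We call $f$ \emph{bounded} if $\|f\|_\infty\le1$, and we write $e(t)=\exp(2\pi it)$ and $\omega=e(1/p)$. A function $P:V\to\mathbb R/\mathbb Z$ is a \emph{polynomial of degree at most $k$} if it is annihilated by any $k+1$ of the operators $\Delta_hP(x)=P(x+h)-P(x)$.

The inverse theorem of Bergelson, Tao and Ziegler \cite{BTZ,TZ1}, extended to low characteristic by Tao and Ziegler \cite{TZ2}, says that a bounded function with large $U^{k+1}$ norm correlates with $e(P)$ for some such $P$. The polynomial inverse conjecture asks for a correlation that is at least a fixed power of the norm. We prove this conjecture.

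\begin{theorem}\label{main}
For every prime $p$ and every positive integer $k$ there is a constant $C$ with the following property. If $0<c\le1/2$ and $f:\F_p^n\to\mathbb C$ is a bounded function with $\|f\|_{U^{k+1}}\ge c$, then there is a polynomial $P:\F_p^n\to\mathbb R/\mathbb Z$ of degree at most $k$ such that $|\E_xf(x)e(-P(x))|\ge c^C$.
\end{theorem}

For the $U^3$ norm this follows from work of Green and Tao \cite{GT} and Samorodnitsky \cite{Sam} together with the proof of Marton's conjecture by Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}. The first quantitative result for a higher norm was that of Gowers and Mili\'cevi\'c \cite{GM1}, who obtained a roughly doubly exponential bound for $U^4$ when $p\ge5$. They raised the questions of higher norms, of low characteristic, and of bounds of power type. In high characteristic they went on to treat all the norms \cite{GM2}, and Mili\'cevi\'c \cite{Mil3} has since obtained quasipolynomial bounds. Very recently Green and Peluse \cite{GP} proved Theorem \ref{main} for $U^4$; they report an independent proof for $p\ge5$ by Albinhassan, Kelbel, Mercuri and Michalewski. In low characteristic, Tidor \cite{Tid} had given explicit bounds for $U^4$, and Mili\'cevi\'c \cite{Mil2} gave bounds of iterated exponential type for $U^5$ and $U^6$ over $\F_2$. A serious obstacle there is that an approximately symmetric multilinear form need not be close to a symmetric one \cite{Mil1}.

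The proof rests on three results about multilinear forms, each with linear bounds. The first is that any $s$ forms lie in an ideal generated by $O(s)$ forms with no non-trivial multilinear syzygies (Corollary \ref{cofinal}). The second is a stability theorem for maps that are additive up to errors of low partition rank (Theorem \ref{stability}). The third is that an ideal with $s$ generators can be enlarged, within an ideal with $O(s)$ generators, to a direct summand for the action of the symmetric group (Theorem \ref{split}). This replaces division by $k!$. With these we show that symmetrization meets no obstruction when $p$ is odd and one explicit obstruction when $p=2$, and we use the function $f$ to rule that one out.

Our two deep inputs are Marton's conjecture and the theorem of Chen and Ye \cite{CY} that partition rank is linear in analytic rank. Several ideas are also borrowed. Extracting multilinear Taylor coefficients at a smooth point, and reducing an error by a constant factor at a time, come from \cite{CM,MZ,CY}. Placing forms in a small regular ideal goes back to Ananyan and Hochster \cite{AH}, and was done with polynomial bounds by Lampert and Ziegler \cite{LZ}. The matrix case of Theorem \ref{stability} is due to Green and Peluse \cite{GP}, and we use their device of charging the rows of an error to one point and the columns to another. Divided powers of symmetric forms were used by Tao and Ziegler \cite{TZ2}. Our use of Brauer quotients follows Brou\'e \cite{Bro} and Bouc \cite{Bou}, and fixed points of $p$-groups on partition complexes were studied by Arone, Dwyer and Lesh \cite{ADL}.

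\section{Overview of the proof}

We argue by induction on $k$. Suppose that $\|f\|_{U^{k+1}}\ge p^{-s}$. Every loss must be a factor $p^{-O(s)}$ in density or a term $O(s)$ in rank. The scheme is as follows.
\begin{enumerate}
\item Many $\partial_hf$ correlate with polynomial phases, whose leading terms are approximately additive in $h$. By the stability theorem, $\partial_{h_1}\cdots\partial_{h_k}f$ correlates with $\omega^{T(h_1,\dots,h_k)}$ for some multilinear form $T$.
\item By Cauchy--Schwarz, $T$ is symmetric modulo an ideal with $O(s)$ generators. We may take the generators to behave exactly like independent variables.
\item The splitting theorem makes $T$ symmetric in $k-1$ of its variables. It is then a $1$-form in a de Rham complex, and it is symmetric if and only if $dT=0$.
\item A Poincar\'e lemma in the generators lets us assume that $dT=0$, or else that $p=2$ and $dT$ is the divided square of $dq$ for a single symmetric form $q$.
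\item In the latter case, the terms of second highest degree in the polynomials from (1) force $q$ to have low rank.
\item We correct the symmetric form $T$ so that it is the $k$th derivative of a polynomial $P$, and apply the inductive hypothesis to $fe(-P)$.
\end{enumerate}

\subsection{Notation}

Let $D$ be a set of $m$ \emph{slots}, with a finite-dimensional $\F_p$-space $V_i$ for each $i\in D$. For a \emph{block} $B\subset D$, let $A_B$ be the space of multilinear forms on $\prod_{i\in B}V_i$, with $A_\emptyset=\F_p$. We make $A=\bigoplus_BA_B$ into a commutative ring by declaring the product of forms on overlapping blocks to be zero. Put $\m=\bigoplus_{B\ne\emptyset}A_B$. Subspaces and ideals of $A$, and linear maps between them, are always graded by blocks.

A \emph{system} is a subspace $W$ of $\m$. It has dimension $|W|$, it generates the ideal $(W)$, and it is \emph{proper} if $W_D=0$. The (partition) \emph{rank} $\rk T$ of $T\in A_D$ is the least $|W|$ for which $T\in\m W$. Thus a non-zero linear form has infinite rank. Choosing the variables one at a time shows that the common zeros of $W$ have density at least $p^{-|W|}$.

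Fix an integer $N>m$. A \emph{pattern} is a set $\cP=\{B_1,\dots,B_t\}$ of disjoint non-empty blocks. We write $B_0$ for the complement of their union. The \emph{weight} of $\cP$ is $\sum_{i\ge1}(N-|B_i|)$, which determines both $t$ and $|B_0|$. Put
\[W^{\cP}=W_{B_1}\otimes\dots\otimes W_{B_t}\otimes A_{B_0}.\]
Elements of $\bigoplus_\cP W^\cP$ are \emph{formal tensors}. A pure one has $t$ \emph{factors} and a \emph{coefficient}. Multiplication defines a map $\ev$ from formal tensors to $A_D$. Let $F^\lambda(W)$ be the sum of the spaces $\ev W^\cP$ over the patterns of weight at least $\lambda$. It depends only on the ideal $(W)$. Note that $(\m W)_D=F^{N-m+1}(W)$, and that a form of rank $s$ lies in $F^{2N-m}(W)$ for some $W$ with $|W|\le2s$.

Constants implied by $O(\cdot)$ depend only on $p$ and the number of slots. To avoid hierarchies of other constants, we often prove a statement by taking an ultraproduct of putative counterexamples. The positive integer $s$ is then nonstandard, and all sets, spaces and maps are internal. We call a quantity \emph{small} if it is at most $Ks$, and a density or correlation \emph{wide} if it is at least $p^{-Ks}$ in modulus, for some standard $K$. A set is wide if its density is, a system is small if its dimension is, and an ideal is small if a small system generates it. If all members of an internal family are small, then one $K$ serves for all of them.

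\subsection{Results that we quote}

A \emph{triple} in a vector space $G$ will mean a solution of $x+y+z=0$. The following form of Marton's conjecture follows from \cite{GGMT1,GGMT2} by Cauchy--Schwarz and the Balog--Szemer\'edi--Gowers lemma.

\begin{theorem}\label{pfr}
Let $s\ge1$, and let $\phi_1,\phi_2,\phi_3:G\to H$ be maps between finite $\F_p$-spaces such that $\phi_1(x)+\phi_2(y)+\phi_3(z)=0$ on a set $\cT$ of triples of density at least $p^{-s}$. Then $\phi_1$ agrees with an affine map on at least $p^{-O(s)}|G|$ of the first coordinates of $\cT$.
\end{theorem}

\begin{theorem}[Chen and Ye \cite{CY}]\label{cy}
If $T$ is a multilinear form in at least two variables and $\E\,\omega^T=p^{-r}$, then $r\le\rk T\le O(r)$.
\end{theorem}

We also use Warning's second theorem: if polynomials over $\F_p$ whose degrees sum to $t$ have a common zero, then their common zeros have density at least $p^{-t}$.

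\begin{corollary}\label{basic}
\begin{enumerate}
\item Let $T(v,w)$ be multilinear, where $v$ and $w$ are non-empty lists of variables. If $\rk T(v,\cdot)\le s$ for a proportion $p^{-s}$ of $v$, then $\rk T=O(s)$. If $v$ is a single variable and $\rk T\le s$, then $\rk T(v,\cdot)\le s$ for all $v$ in a subspace of codimension at most $s$.
\item The forms in $A_D$ that vanish on a given set of density $p^{-t}$ all lie in one ideal $(X)$ with $|X|=O(t)$.
\item Suppose that a multilinear form $T$ is, as a function, a sum of $O(1)$ forms of rank at most $s$ in which some variables have been set equal. If some variable $y$ of $T$ occupies exactly one slot in each of them, then $\rk T=O(s)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion of (1) follows by averaging the bias, and the second by setting the linear factors in $v$ to zero. For (2), apply Theorem \ref{cy} to the form $(x,T)\mapsto T(x)$ and keep the factors that do not involve the variable $T$. In (3), the factors that do not involve $y$ vanish at the origin. By Warning's theorem they vanish with probability $p^{-O(s)}$, which is therefore a lower bound for $\E\,\omega^T$.
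\end{proof}

\section{Placing a system of forms inside a flat one}

\subsection{Regular systems and smooth zeros}

We work in the ultraproduct, and $\e>0$ is standard. A system $U$ is \emph{reducible} if $U\subset\m X$ for some small system $X$. A small system is \emph{$\e$-regular} if all its reducible subspaces have dimension at most $\e s$.

\begin{lemma}\label{regularize}
If $Y$ is $\e$-regular and $X$ is small, then there is a $2\e$-regular system $Y'\supset Y$ with $X\subset(Y')$. It may be taken to be proper if $X$ and $Y$ are.
\end{lemma}

\begin{proof}
Treat the blocks $B$ in decreasing order of size. Choose $U\subset X_B$ with $U\subset Y_B+\m X'$ for some small $X'$ supported on proper subsets of $B$, and with $\dim U$ within $2^{-m}\e s$ of the supremum for such subspaces. Add a complement of $U$ in $X_B$ to $Y$, and add $X'$ to $X$. A reducible subspace of the new $Y_B$ projects to a subspace of this complement of dimension at most $2^{-m}\e s$.
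\end{proof}

\begin{lemma}\label{kernel}
Let $j\in B$, let $W\subset A_B$ be $\e$-regular, and let $X$ be a small system supported on proper subsets of $B$ that contain $j$. For $a\in\prod_{i\in B\setminus j}V_i$, let $X(a)\subset V_j^*$ be spanned by the linear forms obtained by substituting $a$ into elements of $X$, and let $N_X(a)=\{w\in W:w(a,\cdot)\in X(a)\}$. Then the set of $a$ with $\dim N_X(a)\ge2\e s$ is not wide.
\end{lemma}

\begin{proof}
We may assume that $b=|B|\ge2$. Let $\rho$ be the supremum of the standard $t$ such that $\dim N_X(a)\ge ts$ on a wide set for some such $X$, and suppose that $\rho\ge2\e$. Take a standard $\eta>0$ much smaller than $\e$. Choose $X$ and a wide set $E$ on which $\dim N_X(a)$ is within $\eta s$ of $\rho s$. Call two subspaces \emph{close} if their intersection has codimension $O(\eta s)$ in both.

Fix $i\in B\setminus j$. By Cauchy--Schwarz, there is a wide set of quadruples $a^1,\dots,a^4\in E$ that agree outside slot $i$ and satisfy $a_i^4=a_i^1+a_i^2-a_i^3$. Form $X'$ by adding to $X$ the results of substituting $a_i^2$ or $a_i^3$ into slot $i$ of elements of $W$ and $X$. Then $N_X(a^1)+N_X(a^4)\subset N_{X'}(a^1)$. By the choice of $\rho$, the last space has dimension at most $(\rho+\eta)s$ outside a set that is not wide. Fixing $a_i^4$, we obtain a wide subset of $E$ on which $N_X(a)$ is close to $N_X(a')$, where $a'\in E$ is $a$ with its $i$th entry replaced by a fixed vector. Repeating this for each $i$, we find a subspace $U\subset W$ that is close to $N_X(a)$ for all $a$ in a set $E'$ of density at least $p^{-Ks}$, with $K$ standard.

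Now replace each $V_i$ with $i\in B$ by $V_i^L$, where $L$ is a large standard integer. Let $\tilde U\cong U^{L^b}$ be spanned by the forms $u((x_i^{l_i})_{i\in B})$ with $u\in U$ and $l\in[L]^B$. By H\"older's inequality, the $L^{b-1}$ points $(x_i^{l_i})_{i\ne j}$ all lie in $E'$ with probability at least $p^{-KsL^{b-1}}$. Suppose that they do. The spaces $X(a)$ at these points span at most $|X|L^{b-2}$ dimensions, since each form in $X$ misses a slot of $B\setminus j$. The spaces $U(a,\cdot)$ contribute $O(\eta sL^{b-1})$ more. So for large $L$ the common zeros of $\tilde U$ have density $p^{-O(\eta sL^b)}$.

By Corollary \ref{basic}(2), $\tilde U$ has a reducible subspace of codimension $O(\eta sL^b)$. Its projection to one of the $L^b$ copies of $U$ has codimension $O(\eta s)$, and setting the other variables to zero shows that this projection is reducible. Its dimension is at least $(\rho-O(\eta))s>\e s$, a contradiction.
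\end{proof}

\begin{corollary}\label{smooth}
Let $Y$ be $\e$-regular. For all $a\in\prod_iV_i$ outside a set that is not wide, $Y$ has a subspace $Y'$ of codimension $O(\e s)$ on which the map taking a form to its gradient at $a$ is injective. In particular, $a$ can be chosen to be a common zero of $Y$ and any given small system.
\end{corollary}

\begin{proof}
Order the slots. For a block $B$ with last slot $j$, let $N_B$ consist of those $y\in Y_B$ whose $j$th partial gradient at $a$ is a combination of those of the forms in the spaces $Y_{B'}$ with $\max B'=j$ and $B'\not\supset B$. Once the entries of $a$ outside $B$ are fixed, Lemma \ref{kernel} applies to $N_B$. Let $Y'_B$ be a complement of $N_B$. Suppose that the gradients of some non-zero forms $y_B\in Y'_B$ sum to zero. Among the blocks involved, take those with the latest last slot, and among these take one, $B$, that is maximal under inclusion. Then $y_B\in N_B$, a contradiction.
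\end{proof}

\subsection{Substitution at a smooth zero}\label{subst}

Let $a$ and $Y'$ be as in Corollary \ref{smooth}, with $a$ a zero of $Y$. Let $\hat R$ be the ring of formal power series on $\prod_iV_i$ centred at $a$. For $g\in\hat R$, let $[g]_B\in A_B$ be the part of $g(a+x)$ that is linear in each $x_i$ with $i\in B$ and free of the other variables. The map $g\mapsto\sum_B[g]_B$ is a ring homomorphism to $A$. If $T\in A_B$, then $[T]_B=T$, and $[T]_S=0$ unless $S\subset B$. Let $\tilde Y$ be the small system spanned by the forms $[y]_S$ with $y\in Y$.

A basis of $Y'$ extends to a system of coordinates for $\hat R$. So each linear map $\pi:Y'\to Y'$ extends to an endomorphism $\sigma$ of $\hat R$ that fixes the remaining coordinates, and then $\sigma g-g\in Y'\hat R$ for all $g$. Define a linear map $\Sigma:A_D\to A_D$ by $\Sigma T=[\sigma T]_D$. We shall use two facts, both immediate from the product rule.
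\begin{itemize}
\item[(a)] If $T\in A_B$, then $[\sigma T]_B-T\in(\tilde Y)$.
\item[(b)] If $T=\beta\beta'$ has rank one, then $\Sigma T-\beta(a)[\sigma\beta']_D-\beta'(a)[\sigma\beta]_D$ has rank at most $2^m$.
\end{itemize}

\subsection{Syzygies}

For a system $W$, let $\Lambda_2(W)\xrightarrow{\delta}\Lambda_1(W)\xrightarrow{\delta}A$ be the multilinear part of the Koszul complex. Thus $\Lambda_1$ and $\Lambda_2$ are spanned by symbols $e_wF$ and $(e_w\wedge e_{w'})F$, where $w,w'\in W$ and $F\in A$ are forms on disjoint blocks, and $\delta$ is the $A$-linear map with $\delta e_w=w$ and $\delta(e_w\wedge e_{w'})=we_{w'}-w'e_w$. We call $W$, and the ideal $(W)$, \emph{flat} if every cycle in $\Lambda_1(W)$ is a boundary.

\begin{lemma}\label{monomials}
Let $W$ be flat, let $I=(W)$, and let $\bar A$ be a complement of $I$ in $A$. Then $\ev$ is an isomorphism from $\bigoplus_\cP W_{B_1}\otimes\dots\otimes W_{B_t}\otimes\bar A_{B_0}$ to $A_D$. Consequently, it induces an isomorphism
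\[\bigoplus_{\cP\text{ of weight }\lambda}(I/\m I)_{B_1}\otimes\dots\otimes(I/\m I)_{B_t}\otimes(A/I)_{B_0}\cong F^\lambda(I)/F^{\lambda+1}(I).\]
\end{lemma}

\begin{proof}
The first map is clearly onto, so we count dimensions. Write $W=W_0\oplus\langle w\rangle$ with $w\in A_B$. For each block $E\supset B$, Koszul homology gives an exact sequence
\[H_1(W_0)_{E\setminus B}\to H_1(W_0)_E\to H_1(W)_E\to(A/(W_0))_{E\setminus B}\xrightarrow{w}(A/(W_0))_E,\]
and for other blocks $H_1(W_0)_E=H_1(W)_E$. By induction on $|E|$, the system $W_0$ is flat, and the last map is injective. So the Hilbert series of $A/I$, taken in $\mathbb Z[t_i:i\in D]/(t_i^2)$, is that of $A$ multiplied by $\prod_B(1-t_B)^{\dim W_B}$, where $t_B=\prod_{i\in B}t_i$. Since $(1-t_B)^{-1}=1+t_B$, the dimensions agree.
\end{proof}

For $\xi\in\Lambda_1(W)_D$, let $\|\xi\|_W$ be the least $r$ such that $\xi$ differs by a boundary from a sum $\sum_{i\le r}\phi_i\psi_i$ with homogeneous $\phi_i\in\Lambda_1(W)$ and $\psi_i\in\m$. The next lemma says that most of a given relation can be explained by Koszul relations.

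\begin{lemma}\label{onescale}
For every $\e>0$ there exists $M$ with the following property. If $\sum_{i\le s}\beta_i\psi_i=0$, where $\beta_i,\psi_i\in\m$ are forms on complementary blocks, then there are a system $X$ with $|X|\le Ms$ and homogeneous $b_i\in\Lambda_1(X)$ with $\delta b_i=\beta_i$ such that $\|\sum_ib_i\psi_i\|_X\le\e s$.
\end{lemma}

\begin{proof}
Pass to the ultraproduct. Take an $\e$-regular $Y$ and $b_i\in\Lambda_1(Y)$ with $\delta b_i=\beta_i$. Choose $a$ and $Y'$ by Corollary \ref{smooth}, with $Y$ and all the $\psi_i$ vanishing at $a$, and let $\sigma$ correspond to $\pi=0$. Let $j$ run over a basis of a complement of $Y'$, and let $F_j$ be the coefficient of $e_j$ in the cycle $\zeta=\sum b_i\psi_i$. Then $F_j(a)=0$, and applying $\sigma$ to $\delta\zeta=0$ gives $\sum_j\sigma(j)\sigma(F_j)=0$.

For $g\in\hat R$ choose $\hat g\in Y'\otimes\hat R$ with $\delta\hat g=g-\sigma g$. Then
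\[\zeta-\sum_j(e_j-\hat\jmath)F_j+\sum_j\hat F_j\,\sigma(j)\]
is a cycle in $Y'\otimes\hat R$. It is a boundary, because coordinates form a regular sequence. The homomorphism $\hat R\to A$ extends to Koszul complexes by $e_y\mapsto\sum_Se_{[y]_S}$. Apply it and take the component on $D$. This fixes $\zeta$. Since $F_j$ and $\sigma(j)$ vanish at $a$, we get $\|\zeta\|_{\tilde Y}=O(\e s)$.
\end{proof}

\subsection{Minimal systems are flat}

This subsection is finitary. Call a system $W$ \emph{$K$-minimal} if
\[\dim\bigl(W\cap\m(W+X)\bigr)\le|X|/K\]
for every system $X$. This property passes to subspaces of $W$.

\begin{lemma}\label{nearby}
For each $K'$ there exists $C$ such that the following holds for all $K\ge C$. If $W$ is $K$-minimal and $X$ is any system, then there are a decomposition $W=W_0\oplus U$ and a $K'$-minimal system $W'=W_0\oplus Y$ with $W+X\subset(W')$, $|Y|\le C|X|$ and $|U|\le C|X|/K$. If $W=0$ and the $V_i$ are all equal, then $(W')$ can be made invariant under permutations of the slots.
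\end{lemma}

\begin{proof}
Let $L=2^mm!K'$. Among the ideals $I\subset\m$ that contain $W+X$, choose one that minimizes the \emph{cost} $\sum_BL^{|B|}\dim(I/\m I)_B$. Put $U=W\cap\m I$, let $W_0$ be a complement of $U$ in $W$, and extend $W_0$ to a complement $W'=W_0\oplus Y$ of $\m I$ in $I$.

Given $X'$ and $B$, add to $I$ the part of $X'$ supported on proper subsets of $B$. The cost increases by at most $L^{|B|-1}|X'|-L^{|B|}\dim(W'\cap\m(W'+X'))_B$, and this must be non-negative. Hence $W'$ is $K'$-minimal. For the last assertion, minimize over invariant ideals and add all permutations of that part of $X'$.

Finally, $|U|\le|Y|/K$ because $W$ is $K$-minimal. Comparing the costs of $I$ and $(W+X)$ gives $|Y|\le L^m(|X|+|U|)$. So we can take $C=2L^m$.
\end{proof}

\begin{theorem}\label{flat}
There exists $K=K(p,m)$ such that every $K$-minimal system is flat.
\end{theorem}

\begin{proof}
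We use induction on $m$. Let $K_0$ be a constant that works for fewer slots, and let $K_1\ge K_0$ be large enough for Lemma \ref{nearby} with $K'=K_0$. We first prove two claims.

\emph{Claim 1. Let $W$ be $K_1$-minimal, let $B\ne D$ and let $J$ be a system. Then there are a graded subspace $\Phi\subset\Lambda_1(W)$ and a system $Y$, both of dimension $O(|J|)$, such that every $\xi\in\Lambda_1(W)_B$ with $\delta\xi\in(J)$ lies in $\delta\Lambda_2(W)+A\Phi+Y\Lambda_1(W)$.}

Discard the slots outside $B$ and apply Lemma \ref{nearby} with $X=J$, so that $W'$ is flat. Write $\xi=\xi_0+\xi_U$ with $\xi_0\in\Lambda_1(W_0)$ and $\xi_U\in\Lambda_1(U)$. For $j$ in a basis of $J+U$, choose $b_j\in\Lambda_1(W')$ with $\delta b_j=j$. As $\delta\xi_0\in(J+U)$, some element $\xi_0-\sum b_jG_j$ is a cycle, and hence a boundary. Now delete all terms that involve some $e_y$ with $y\in Y$. This takes boundaries into $\delta\Lambda_2(W_0)+Y\Lambda_1(W_0)$. So we can let $\Phi$ be spanned by what remains of the $b_j$ and by the $e_u$ with $u\in U$.

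\emph{Claim 2. If $W_0\oplus Y$ is $K_1$-minimal and $\xi\in\Lambda_1(W_0)_D$, then $\|\xi\|_{W_0}=O(\|\xi\|_{W_0\oplus Y})$.}

Removing one block at a time, we may assume that $Y=Y_B$, and the case $B=D$ is trivial. Suppose that $\xi=\delta H+\sum_{i\le r}\phi_i\psi_i$. Write $H=H_0+\sum_ye_y\wedge H_y$, where $y$ runs over a basis of $Y$, $H_0\in\Lambda_2(W_0)$ and $H_y\in\Lambda_1(W_0)_{D\setminus B}$. The coefficient of $e_y$ shows that $\delta H_y\in(\psi_1,\dots,\psi_r)$. The remaining terms show that $\|\xi-\sum_yyH_y\|_{W_0}\le r$. Apply Claim 1 to all the $H_y$ at once, and collect terms according to bases of the two spaces it provides. This gives $\|\sum_yyH_y\|_{W_0}=O(r)$, as required.

Now choose $\e>0$ sufficiently small in terms of the constant in Claim 2, take $M$ from Lemma \ref{onescale}, and let $K$ be large in terms of $K_1$ and $M/\e$. Let $W$ be $K$-minimal and let $\xi\in\Lambda_1(W)_D$ be a cycle. Since $W\cap\m W=0$, the number $s=\|\xi\|_W$ is finite. Suppose that $s\ge1$. We may assume that $\xi=\sum_{i\le s}\phi_i\psi_i$.

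Apply Lemma \ref{onescale} with $\beta_i=\delta\phi_i$, and then Lemma \ref{nearby} with $K'=K_1$. We get $|U|\le\e s$. Since $W+X\subset(W')$, there are $A$-linear chain maps from the Koszul complexes of $W$ and of $X$ to that of $W'$, the first being the identity on $\Lambda_1(W_0)$. The images of $\phi_i$ and $b_i$ differ by a cycle on a proper block, which is a boundary by induction. So the image of $\xi$ has norm at most $\e s$. Write $\xi=\xi_0+\xi_U$ as before. Then $\xi_U$ is a sum of at most $\e s$ products $\phi\psi$, so $\|\xi_0\|_{W'}\le2\e s$. By Claim 2, $s\le\|\xi_0\|_{W_0}+\e s=O(\e s)$, which is a contradiction.
\end{proof}

\begin{corollary}\label{cofinal}
Every system $X$ is contained in $(W)$ for some flat system $W$ with $|W|=O(|X|)$. If the $V_i$ are equal, then $(W)$ can be made invariant under permutations of the slots.
\end{corollary}

\section{A stability theorem for maps into multilinear forms}

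\begin{theorem}\label{stability}
Let $s$ be a positive integer, let $G$ be a finite $\F_p$-space, and let $\phi_1,\phi_2,\phi_3:G\to A_D$. Suppose that $\rk(\phi_1(x)+\phi_2(y)+\phi_3(z))\le s$ on a set $\cT$ of triples of density at least $p^{-s}$. Then there is an affine map $L:G\to A_D$ such that $\rk(\phi_1(x)-L(x))=O(s)$ for at least $p^{-O(s)}|G|$ of the first coordinates $x$ of $\cT$.
\end{theorem}

We shall deduce this from the following lemma, in which every triple is assumed to be good.

\begin{lemma}\label{round}
For every $\e>0$ there exists $K$ with the following property. Let $m\ge2$ and $s\ge1$, and suppose that $\phi:G\to A_D$ satisfies $\rk(\phi(x)+\phi(y)+\phi(z))\le s$ for all triples. Then there are $\phi':G\to A_D$ and $T_0\in A_D$ such that $\rk(\phi(x)-\phi'(x))\le Ks$ for all $x$, and $\rk(\phi'(x)+\phi'(y)+\phi'(z)-T_0)\le\e s$ for a proportion at least $p^{-\e s}/4$ of the triples.
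\end{lemma}

\subsection{Linear algebra with formal tensors}

We return to the ultraproduct. Fix $\lambda\ge2N-m$ and a proper $\e$-regular system $J$. In this subsection, formal tensors have weight $\lambda$ and their factors lie in a small proper system. Each pattern has at least two blocks, and we order them in some fixed way.

Write $\zeta\approx0$ if $\ev\zeta$ is within rank $O(\e s)$ of $F^{\lambda+1}(X)+(J)$ for some small $X$. For systems $U$ and $U'$, let $\langle U:U'\rangle$ be spanned by the pure tensors whose first factor lies in $U$ or whose second factor lies in $U'$. Write $\zeta\prec\langle U:U'\rangle$ if $\zeta\approx\zeta'$ for some $\zeta'\in\langle U:U'\rangle$.

\begin{lemma}\label{faithful}
Let $Y\supset J$ be proper and $O(\e)$-regular, and let $\zeta\approx0$ have its factors in $Y$. If $\pi,\pi':Y\to Y$ are linear and vanish on $J$, then $(\pi\otimes\pi')\zeta\approx0$, where $\pi$ acts on first factors and $\pi'$ on second factors.
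\end{lemma}

\begin{proof}
It is enough to show that $\pi\zeta\approx0$ when a single map $\pi$ that vanishes on $J$ is applied to every factor. Indeed, given $\cP$, we can take this map to be zero on blocks outside $\cP$, to be the two given maps on $B_1$ and $B_2$, and to be a projection with kernel $J$ on the other blocks of $\cP$.

Enlarging $Y$ by Lemma \ref{regularize}, we may write $\ev\zeta=\ev\zeta'+\sum_jjG_j+\sum_i\beta_i\beta_i'$. Here $\zeta'$ has factors in $Y$ and weights greater than $\lambda$, $j$ runs over a basis of $J$, and the last sum has $O(\e s)$ terms. Choose $a$ and $Y'$ by Corollary \ref{smooth} so that $Y$ and all the $G_j,\beta_i,\beta'_i$ vanish at $a$. Project the factors of $\zeta$ and $\zeta'$ to $Y'$, and the forms $j$ to $J\cap Y'$. This adds to the last sum $O(\e s)$ more products of two forms that vanish at $a$. Compose $\pi$ with the projection to $Y'$ as well. These changes alter $\ev\pi\zeta$ by rank $O(\e s)$.

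Now apply the operator $\Sigma$ of Subsection \ref{subst}. It annihilates $\sum jG_j$, and by (b) it takes the last sum to a form of rank $O(\e s)$. It takes $y_1\cdots y_tC$ to a sum of products $[\pi y_1]_{S_1}\cdots[\pi y_t]_{S_t}[\sigma C]_{S_0}$ with $\emptyset\ne S_i\subset B_i$ for $i\geq1$. By (a), this sum is $\pi y_1\cdots\pi y_tC$ plus terms of greater weight with factors in $\tilde Y$. The result follows.
\end{proof}

For a small system $U$, let $\dim^*U$ be the infimum of the standard part of $s^{-1}\dim(U/U_0)$ over the reducible $U_0\subset U$. Put $\dim^*(U\mid U')=\dim^*(U+U')-\dim^*U'$. This can only decrease when the ideal $(U')$ is enlarged. Say that $U_1$ and $U_2$ are \emph{independent over} $U_0$ if
\[\dim^*(U_1\mid U_0+J)-\dim^*(U_1\mid U_2+U_0+J)=O(\e).\]
We omit $U_0$ when it is zero.

Given finitely many small proper systems, we can place them in $(Y)$ for a proper $2\e$-regular $Y\supset J$. We then replace each of their elements, linearly and fixing $J$, by an element of $Y$ congruent to it modulo $\m Y$. This does not change $\dim^*$, and it does not change any formal tensor up to $\approx$. For subspaces of $Y$, we have $\dim^*=s^{-1}\dim+O(\e)$. We call this \emph{passing to a regular system}.

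\begin{corollary}\label{intersect}
If $\zeta\prec\langle U_1:U'\rangle$ and $\zeta\prec\langle U_2:U'\rangle$, and $U_1$ and $U_2$ are independent over $U_0$, then $\zeta\prec\langle U_0:U'\rangle$. The same holds with the two factors interchanged.
\end{corollary}

\begin{proof}
Pass to a regular system $Y$. The intersection $Z$ of the two spaces $U_i+U_0+J$ exceeds $U_0+J$ by $O(\e s)$ dimensions. Choose $\pi_i$ vanishing on $U_i+U_0+J$ such that $1-\pi_1-\pi_2$ has image in $Z$, and let $\pi'$ be a projection with kernel $U'+J$. By Lemma \ref{faithful}, $((\pi_1+\pi_2)\otimes\pi')\zeta\approx0$. So $\zeta\prec\langle Z:U'+J\rangle$, which suffices.
\end{proof}

Below, ``almost all'' means all outside a set of Loeb measure $O(\e)$.

\begin{lemma}\label{independent}
Let $U_x$, $P(y,y')$ and $R(x,y)$ be internal families of small proper systems, indexed by elements of $G$.
\begin{enumerate}
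\item We can replace $J$ by a proper $\e$-regular system that generates a larger ideal, in such a way that for almost all $(x_0,\dots,x_4)$, each $U_{x_i}$ is independent of the sum of the other four.
\item There is an internal family of small proper systems $U'_y$ such that for almost all $(x,y,y')$, the systems $P(y,y')$ and $R(x,y)+R(x,y')$ are independent over $U'_y+U'_{y'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose the new $J$ so that $\E_x\dim^*(U_x\mid J)$ is within $\e^2$ of its infimum. Adding four further systems lowers this by at most $\e^2$, and Markov's inequality applies. For (2), put $U'_y=\sum_{i\le r}R(x_i,y)$ with $x_1,\dots,x_r$ random. The expectation of $\dim^*(P(y,y')\mid U'_y+U'_{y'}+J)$ is bounded and decreasing in $r$. So for some standard $r$ it drops by at most $\e^2$ at the next step. Fix suitable $x_1,\dots,x_r$ and use Markov's inequality again.
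\end{proof}

\subsection{Reducing the error}

\begin{proof}[Proof of Lemma \ref{round}]
Pass to the ultraproduct and write $E(x,y,z)=\phi(x)+\phi(y)+\phi(z)$. It is enough to obtain the conclusion with $O(\e)$ in place of $\e$. We claim that for each $\lambda$ we can change the values of $\phi$ by small rank and find $J$ and a small $X$ such that, for almost all triples, $E$ is within rank $O(\e s)$ of $F^\lambda(X)+(J)$. Here $X$ may depend on the triple but $J$ may not. The claim holds for $\lambda=2N-m$ with $J=0$.

Suppose that it holds for $\lambda$. Represent $E(x,y,z)$, for almost all triples, by a formal tensor of weight $\lambda$, which we denote by the same symbol. Up to $\approx$ it is symmetric in $x,y,z$. Enlarging the ideal $(J)$ preserves all relations $\approx$ and $\prec$.

\emph{Step 1.} Fix a typical $b\in G$ and put $\alpha(y,y')=E(y,b,-y-b)-E(y',b+y-y',-y-b)$. If $(x,y,z)$ and $(x,y',z')$ are triples, then expanding in terms of $\phi$ gives
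\[\zeta:=E(x,y,z)-E(x,y',z')\approx\alpha(y,y')-\alpha(z',z).\]
Let $P(y,y')$ contain the factors of $\alpha(y,y')$, and let $R(x,y)$ contain those of $E(x,y,z)$. Then $\zeta\prec\langle P(y,y'):P(z',z)\rangle$ and $\zeta\in\langle R(x,y)+R(x,y'):0\rangle$. Apply Lemma \ref{independent}(2) and Corollary \ref{intersect} to the first factor, and then in the same way, with $z$ in place of $y$, to the second. We obtain a family $U_y$ such that, almost always,
\begin{equation}\label{cover}
E(x,y,z)-E(x,y',z')\prec\langle U_y+U_{y'}:U_z+U_{z'}\rangle.
\end{equation}

\emph{Step 2.} Apply Lemma \ref{independent}(1) to this family. Take triples $(x,y_i,z_i)$ for $0\le i\le4$, and write $E_i=E(x,y_i,z_i)$ and $S_i=\langle U_{y_i}:U_{z_i}\rangle$. We show that almost always there is a formal tensor $F$ with $F-E_i\prec S_i$ for all $i$.

Pass to a regular system $Y$. After discarding $O(\e s)$ dimensions, we may assume that $J$ and the $U_{y_i}$ form a direct sum. Let $\pi_0,\dots,\pi_4,\pi_5$ be the projections to the $U_{y_i}$ and to a complement of this sum. Define $\pi_i'$ in the same way from the $U_{z_i}$. For each $u,v$ choose an index $i(u,v)\le4$ different from both, and put $F=\sum_{u,v}(\pi_u\otimes\pi_v')E_{i(u,v)}$. Then
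\[F-E_i\approx\sum_{u,v}(\pi_u\otimes\pi'_v)(E_{i(u,v)}-E_i).\]
The terms with $u=i$ or $v=i$ lie in $S_i$, and the others are $\approx0$ by \eqref{cover} and Lemma \ref{faithful}.

The conditions with $1\le i\le4$ already determine $F$ up to $\approx$. Indeed, if $\zeta\prec S_i$ for these $i$, then Corollary \ref{intersect} gives $\zeta\prec\langle0:U_{z_1}+U_{z_2}\rangle$ and $\zeta\prec\langle0:U_{z_3}+U_{z_4}\rangle$, and hence $\zeta\approx0$. By countable additivity, one standard bound serves for all the small systems involved in almost all configurations. Fix typical $y_1,\dots,y_4$, and for each $x$ choose $F(x)$ satisfying these four conditions with that bound, taking $F(x)=0$ if there is no such tensor. Then
\begin{equation}\label{edge}
E(x,y,z)-F(x)\prec\langle U_y:U_z\rangle
\end{equation}
for almost all triples.

\emph{Step 3.} Enlarge $U_x$ to contain the factors of $F(x)$, and apply Lemma \ref{independent}(1) again. Put $E'=E(x,y,z)-F(x)-F(y)-F(z)$. For almost all triples, \eqref{edge} holds for all six orderings, so $E'\prec\langle U_u:U_v\rangle$ whenever $u$ and $v$ are two different entries of the triple. By Corollary \ref{intersect}, $E'\prec\langle0:U_z\rangle$ and $E'\prec\langle0:U_y\rangle$, and therefore $E'\approx0$. Replacing $\phi$ by $\phi-\ev F$ proves the claim for $\lambda+1$.

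\emph{Step 4.} When $\lambda>mN$, the claim says that at least half the triples satisfy $E=\sum_jjG_j+\sum_{i\le r}\beta_i\beta_i'$, where $j$ runs over a basis of $J$ and $r=O(\e s)$. Choose a zero $a$ of $J$ one slot at a time, each entry being uniform subject to the equations whose last slot it is. For each of these triples, all the $\beta_i$ and $\beta'_i$ vanish at $a$ with probability at least $p^{-2r}$. The law of $a$ is at most $p^{|J|}$ times the uniform measure, so the probability of the exceptional set of Corollary \ref{smooth} is not wide. We can therefore fix a non-exceptional $a$ that serves for a proportion $p^{-2r}/4$ of the triples.

Let $J'\subset J$ be the resulting subspace, let $\Sigma$ correspond to $\pi=0$, and put $\phi'=\Sigma\phi$. By (a), $\phi(x)-\phi'(x)$ has small rank. Take the basis of $J$ to extend one of $J'$. By (b), for the triples in question $\Sigma E$ is within rank $O(\e s)$ of $\sum_{j\notin J'}G_j(a)[\sigma j]_D$. This sum takes only $p^{O(\e s)}$ values, and we let $T_0$ be the most popular one.
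\end{proof}

\subsection{From a few triples to all triples}

The idea is to exchange the roles of $G$ and the first slot.

\begin{proof}[Proof of Theorem \ref{stability}]
If $m=1$, then the errors vanish and we apply Theorem \ref{pfr}. We use induction on $m$, and for fixed $m$ on $s$. Let $C$ be the constant we are trying to establish. The implied constants below do not depend on $C$.

For $\tau\in\cT$, Corollary \ref{basic}(1) gives a subspace $K_\tau\subset V_1$ of codimension at most $s$ such that the error at $\tau$ still has rank at most $s$ after any $v\in K_\tau$ is substituted into the first slot. Let $\cT_v=\{\tau:v\in K_\tau\}$. Apply the case of $m-1$ slots repeatedly, each time discarding first coordinates that lie in few of the remaining triples. This partitions $\cT_v$, apart from a set of triples of density $p^{-2s-10}$, into at most $M=p^{O(s)}$ \emph{cells}, on each of which $\phi_1(x)(v,\cdot)$ is within rank $O(s)$ of an affine function of $x$.

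Choose $\tau\in\cT$ and then $v,v'\in K_\tau$ uniformly. For each of $v$, $v'$ and $v+v'$, the probability that $\tau$ lies in none of the corresponding cells is at most $p^{-10}$. The probability that it lies in three cells whose intersection has density less than $\gamma$ is at most $p^{3s}M^3\gamma$. Take $\gamma=p^{-3s-10}M^{-3}$, and fix $\tau$ such that $99\%$ of the pairs $(v,v')$ avoid all these events.

Let $\psi(v)$ be the linear part of the affine function attached to the cell of $\cT_v$ that contains $\tau$, or zero if there is no such cell. It is a multilinear form on $G\times V_2\times\dots\times V_m$. For $99\%$ of the pairs, $\psi(v)+\psi(v')-\psi(v+v')$ has rank $O(s)$ whenever we substitute a difference of two first coordinates from the intersection. By Corollary \ref{basic}(1), it has rank $O(s)$ itself.

It follows that for every $u\in K_\tau$, the forms $\psi(u+v)-\psi(v)$ and $\psi(u+v')-\psi(v')$ are within rank $O(s)$ for $98\%$ of the pairs $(v,v')$. So there is a form $\psi'(u)$ within rank $O(s)$ of $\psi(u+v)-\psi(v)$ for $98\%$ of $v$. By telescoping, $\psi'$ satisfies the hypothesis of Lemma \ref{round} with some $s_1=O(s)$. Moreover, at least half of all $v$ are \emph{good}, meaning that $\rk(\psi(v)-\psi'(v))=O(s)$ and that the cell of $\cT_v$ containing $\tau$ has density at least $\gamma$.

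Apply Lemma \ref{round} to $\psi'$ with a sufficiently small constant $\e$. If $\e s_1<1$, apply Theorem \ref{pfr} to the result. Otherwise apply the inductive hypothesis with the parameter $\lceil\e s_1\rceil+2=O(\e s)<s$. In either case $\psi'$ is within rank $R$ of an affine map on a set of density $p^{-R}$, where $s\le R=O(Ks+C\e s)$. Since $\psi'$ respects all triples up to rank $O(s)$, we may translate this set so that half its elements are good. Thus there are a linear map $\Psi$, which we extend to $V_1$, and a form $T_1$ such that $\rk(\psi(v)-\Psi(v)-T_1)=O(R)$ for a set of good $v$ of density $p^{-O(R)}$.

Put $\Phi(x)(v,\cdot)=\phi_1(x)(v,\cdot)-\Psi(v)(x,\cdot)$. For each such $v$, restrict $x$ to a suitable coset of the subspace that Corollary \ref{basic}(1) provides for $\psi(v)-\Psi(v)-T_1$. We obtain forms $c_v$ such that $\Phi(x)(v,\cdot)$ is within rank $O(R)$ of $T_1(x,\cdot)+c_v$, for a set of pairs $(x,v)$ of density $p^{-O(R)}$ in which each $x$ is a first coordinate of $\cT$. Counting $4$-cycles, we find that $(\Phi(x)-\Phi(x'))(v-v',\cdot)$ has rank $O(R)$ with probability $p^{-O(R)}$. Fixing $x'$ and using Corollary \ref{basic}(1) gives the conclusion with the bound $O(R)=O(Ks+C\e s)$. This is at most $Cs$ if we choose $\e$ small and then $C$ large.
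\end{proof}

\section{Making small ideals split}

From now on we work in the ultraproduct, and every $V_i$ is the same space $V$, with a fixed basis. An \emph{invariant} ideal is one that is preserved by all permutations of the slots.

\begin{theorem}\label{split}
Let $I$ be a small invariant ideal and let $\Gamma$ be a group of permutations of $D$. Then there is a small invariant ideal $I'\supset I$ with the following properties.
\begin{enumerate}
\item There is a $\Gamma$-equivariant linear map $A_D\to I'_D$ that is the identity on $I_D$.
\item If $\Gamma$ fixes a slot, then there is a $\Gamma$-equivariant linear map $\rho:A_D\to\bigoplus_{\cP\ne\emptyset,\{D\}}(I')^\cP$ such that $\ev\rho$ is the identity on $(\m I)_D$.
\end{enumerate}
\end{theorem}

The proof occupies this section and is by induction on $m$, the case $m=1$ being trivial. By averaging over the cosets of a Sylow subgroup, we may assume that $\Gamma$ is a $p$-group.

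\subsection{A resolution by permutation modules}

We recall some facts about permutation modules for the $p$-group $\Gamma$ over $\F_p$ (see \cite{Bro}). The transitive ones $\F_p[\Gamma/Q]$ are indecomposable, so a direct summand of a permutation module is a permutation module. The \emph{Brauer quotient} $X(Q)$ is the space $X^Q$ of invariants modulo the transfers from proper subgroups of $Q$. If $\Gamma$ permutes a basis of $X$, then the basis elements fixed by $Q$ form a basis of $X(Q)$.

In particular, $A_D(Q)$ is the space $A_{D/Q}$ of multilinear forms with one slot for each orbit of $Q$. The quotient map $\theta_Q$ takes a $Q$-invariant form to the function obtained by setting the variables in each orbit equal. This is because the other monomials cancel in groups of $p$, and $x^p=x$ in $\F_p$.

A suitable power of a map as in (1) is a projection. So the inductive hypothesis, used on blocks of increasing size, shows that any small proper system lies in what we shall call a \emph{split ideal}. This is an invariant ideal $M$, generated on proper blocks and contained in a small ideal, such that $M_B$ is the image of a $\mathrm{Sym}(B)$-equivariant projection $e_B$ of $A_B$ for each $B\ne D$. We take the $e_B$ to correspond to each other under bijections of blocks.

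Let $\Pi$ be the set of partitions of $D$ into at least two blocks, ordered so that finer partitions are smaller. For $\pi\in\Pi$ put $M_\pi=\sum_{B\in\pi}M_BA_{D\setminus B}$. This is the kernel of $\bigotimes_{B\in\pi}(1-e_B)$, so it is a summand of $A_D$ for the stabilizer of $\pi$. Define a complex $C=C(M)$ by
\[C_{-1}=A_D,\qquad C_n=\bigoplus_{\pi_0<\dots<\pi_n}M_{\pi_0}\quad(n\ge0),\]
with the usual simplicial boundary $\delta$. Its terms are permutation modules, and $\delta C_0=M_D$. By inclusion--exclusion, $\delta:C_0\to A_D$ is the composite of $\ev$ with the equivariant map that takes $T\in M_\pi$ to the formal tensor
\begin{equation}\label{incexc}
\sum_{\emptyset\ne\cP\subset\pi}(-1)^{|\cP|-1}\Bigl(\prod_{B\in\cP}e_B\Bigr)T\in\bigoplus_\cP M^\cP.
\end{equation}

Let $\mathcal F$ be an additive functor from finite permutation modules to finite-dimensional vector spaces. We apply it to internal modules as well. Say that $H_n(\mathcal FC)$ is \emph{negligible} if each split ideal $M$ lies in another, $M'$, such that the map $H_n(\mathcal FC(M))\to H_n(\mathcal FC(M'))$ has small rank, and is zero if $\Gamma$ fixes a slot. In a natural exact sequence of three such groups, if the outer two are negligible then so is the middle one.

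\begin{lemma}\label{brauer}
For each $Q\le\Gamma$ and $n\ge0$, the homology $H_n(C(Q))$ is negligible.
\end{lemma}

\begin{proof}
We have $C_n(Q)=\bigoplus M_{\pi_0}(Q)$, summed over the chains in the poset $\Pi^Q$ of $Q$-invariant partitions. Each $\pi\in\Pi^Q$ induces a partition $\bar\pi$ of $D/Q$, possibly with only one block. If $B\in\pi$ has stabilizer $Q_B$, then its image $\bar B$ is $B/Q_B$. Choose bases of $M_B$ and $\ker e_B$ that are permuted by $Q_B$, and transport them along the orbits of blocks. Then $Q$ permutes the product basis of $A_D$. Looking at the fixed elements, we find that
\[M_\pi(Q)=\sum_{B\in\pi}\theta_{Q_B}(M_B^{Q_B})\,A_{(D/Q)\setminus\bar B}.\]

For an ideal $J$ on the slots $D/Q$, form a complex $C^Q(J)$ in the same way, using the poset $\Pi^Q$ and the coefficients $J_{\bar\pi}$. The forms in $\theta_{Q_B}(M_B^{Q_B})$ have a wide set of common zeros, by Warning's theorem. So by Corollary \ref{basic}(2), $C(Q)\subset C^Q(J)$ for some small $J$, which we may take to be flat by Corollary \ref{cofinal}. Conversely, a form on $\bar B$ lifts to a $Q_B$-invariant form on $B$ if we substitute the coordinatewise product of the variables in each orbit, and this takes small ideals into small ideals. So $C^Q(J)\subset C(M')(Q)$ for some split ideal $M'$. It is therefore enough to bound the homology of $C^Q(J)$.

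Lemma \ref{monomials} splits $A_{D/Q}$ into summands indexed by the patterns $\cP$ on $D/Q$. The space $J_{\bar\pi}$ is the sum of those for which some block of $\cP$ lies within a block of $\bar\pi$. Let $\Pi_\cP$ be the set of $\pi\in\Pi^Q$ with this property. Then $C^Q(J)$ is the direct sum over $\cP$ of the summand for $\cP$ tensored with the augmented chain complex of the poset $\Pi_\cP$.

If $\cP=\emptyset$, then $\Pi_\cP$ is empty. If $\cP=\{D/Q\}$, then the summand has small dimension, and $\Pi_\cP$ is empty when $Q$ fixes a slot. In all other cases we claim that $\Pi_\cP$ is acyclic. It is a union of up-sets, one for each block of $\cP$. Any intersection of these has the form $\{\pi\in\Pi^Q:\bar\pi\ge\bar\kappa\}$, where $\bar\kappa$ is a partition of $D/Q$ with at least two blocks. Let $\kappa$ be its inverse image in $D$. The common refinement $\pi\wedge\kappa$ lies in this intersection whenever $\pi$ does, and the inequalities $\pi\ge\pi\wedge\kappa\le\kappa$ contract the intersection to a point. The claim follows by Mayer--Vietoris.
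\end{proof}

\subsection{Extracting a direct summand}

For a permutation module $X$, let $S_Q(X)$ be the image of the norm map of $N_\Gamma(Q)/Q$ on $X(Q)$. If $X=\bigoplus_Q\F_p[\Gamma/Q]\otimes X_Q$, with one $Q$ from each conjugacy class, then $S_Q(X)\cong X_Q$. Our additive functors are the finite-dimensional modules for the endomorphism algebra of $\bigoplus_Q\F_p[\Gamma/Q]$. So they have finite length, and the $S_Q$ are the simple ones.

A map on which every $S_Q$ is injective is a split injection. Call a map \emph{radical} if every $S_Q$ takes it to zero. A composite of $n_0$ radical maps is zero, where $n_0=O(1)$ is the length of the forgetful functor.

\begin{corollary}\label{allfunctors}
$H_n(\mathcal FC)$ is negligible for every $\mathcal F$ and every $n\ge0$.
\end{corollary}

\begin{proof}
Use descending induction on $n$, noting that $C_n=0$ for $n\ge m$. The exact sequence $H_{n+1}(C(Q)/S_QC)\to H_n(S_QC)\to H_n(C(Q))$ and Lemma \ref{brauer} deal with the simple functors. A composition series deals with the rest.
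\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Choose a split ideal $M$ with $M_B\supset I_B$ for all $B\ne D$, so that $(\m I)_D\subset\delta C_0$. Write $C_0=X_1\oplus X_2$, where $\delta$ is a split injection on $X_1$ and radical on $X_2$. Each $S_Q(X_2)$ consists of cycles. By Corollary \ref{allfunctors}, there are a larger split ideal, with complex $C'$, and a decomposition $X_2=X_3\oplus X_4$, such that each $S_Q(X_4)$ consists of boundaries in $S_QC'$, and $X_3$ has small dimension and is zero if $\Gamma$ fixes a slot. Hence there is an equivariant map $g:X_4\to C'_1$ for which $r=1-\delta g:X_4\to C'_0$ is radical. Extend $r$ by zero to $C_0$. Then
\[\delta x-\delta r(x)\in\delta X_1+\delta X_3\qquad(x\in C_0).\]

Repeat this with $C'$, choosing $X_1'$ to contain $X_1$, and continue for $n_0$ steps. The composite of the maps $r$ is then zero. So for some split ideal, with complex $C^*$, we have $(\m I)_D\subset\delta X_1^*+Z$, where $\delta$ is a split injection on $X_1^*\subset C_0^*$, and $Z$ has small dimension and is zero if $\Gamma$ fixes a slot. A left inverse of this injection, followed by \eqref{incexc}, gives (2).

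For (1), enlarge $Z$ so that $I_D\subset\delta X_1^*+Z$, and take $Z$ inside a complement $\bigoplus_Q\F_p[\Gamma/Q]\otimes X_Q$ of $\delta X_1^*$. The components of $Z$ span subspaces of the $X_Q$ of small dimension. So $Z$ lies in a summand of small dimension, which we add to $\delta X_1^*$.
\end{proof}

\section{A symmetry argument in every characteristic}

Fix $k$ and $N=k+1$. In this section an \emph{ideal} is a small flat invariant ideal on $k$ slots, and $A_m$ denotes the forms on the first $m\le k$ slots. To \emph{enlarge} an ideal is to replace it by a larger one that depends on that ideal only, and not on the forms under discussion. Corollary \ref{cofinal} restores flatness after each enlargement. We write $T\sim T'$ if $T-T'$ has small rank.

\subsection{Lifting invariants}

\begin{lemma}\label{lift}
Every ideal $I$ has an enlargement $I'$ such that, for $\Gamma\le S_m$, each $T\in A_m$ that is $\Gamma$-invariant modulo $I$ is congruent modulo $I'$ to a $\Gamma$-invariant form. If $\Gamma$ fixes a slot, then the same is true with $\m I$ and $\m I'$.
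\end{lemma}

\begin{proof}
Subtract from $T$ its image under the map given by Theorem \ref{split}.
\end{proof}

Let $\Gamma=S_a$ permute the first $a$ slots. A $\Gamma$-invariant formal tensor is a linear combination of orbit sums of pure tensors in which each factor, and the coefficient, is symmetric in those of the first $a$ slots that it involves. We call these orbit sums \emph{monomials}.

\begin{lemma}\label{tame}
Every ideal $I$ has an enlargement $I'$ such that each $S_a$-invariant $T\in F^\lambda(I)\subset A_m$ is the evaluation of an $S_a$-invariant formal tensor with factors in $I'$ and weights at least $\lambda$.
\end{lemma}

\begin{proof}
Use induction on $m$. The statement is trivial if $\lambda\le N-m$. Suppose first that $a<m$. Theorem \ref{split}(2) gives an invariant formal tensor with weights at least $\mu=N-m+1$, and we show how to increase $\mu$ as long as $\mu<\lambda$. Choose bases for the spaces of symmetric factors that extend bases of their intersections with $\m I$. Choose bases for the spaces of symmetric coefficients that extend bases of their intersections with $I$. By Lemma \ref{monomials}, each monomial of weight $\mu$ that occurs has a factor in $\m I$ or a coefficient in $I$. In the first case expand that factor by the inductive hypothesis. In the second, regard the coefficient as a factor. Either way the weight goes up.

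Now let $a=m$, and consider the image of $T$ in $F^\lambda/F^{\lambda+1}$. By the case $a=m-1$, after an enlargement its tensor factor on any block that misses the last slot lies in the image of the symmetric forms in $I$. All blocks are proper, so by $S_m$-invariance this holds for every block. The coefficients lift to symmetric forms by Lemma \ref{lift}. So we can subtract the evaluation of an invariant formal tensor of weight $\lambda$ and proceed to weight $\lambda+1$.
\end{proof}

\subsection{The de Rham complex}

For a sequence $M=(M_m)$ of $S_m$-modules, let $\Omega^jM_m$ consist of the elements of $M_m$ that are invariant under permutations of the first $m-j$ slots and transform by the sign character under permutations of the last $j$. We call the elements of $\Omega^jA$ \emph{$j$-forms}. The formula
\[d\xi(x;h_0,\dots,h_j)=\sum_i(-1)^i\xi(x,h_i;h_0,\dots,\widehat{h_i},\dots,h_j),\]
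where $x$ is a list of $m-j-1$ variables, makes $\Omega M$ into a complex. A $1$-form is closed exactly when it is symmetric. So $H^0(\Omega M_m)=H^1(\Omega M_m)=0$ whenever $m\ge1$.

With the shuffle product, $\Omega A$ is a graded commutative differential algebra. For a complex $\cC$ put $\Div\cC=\bigoplus_t(\cC^{\otimes t})^{S_t}$, with the usual sign rule. This takes direct sums to tensor products, and we write $y^{[t]}$ for $y^{\otimes t}$. Let $I$ be an ideal, let $W=I/\m I$ and let $\gr=\bigoplus_\lambda F^\lambda(I)/F^{\lambda+1}(I)$. Taking invariants in Lemma \ref{monomials}, one orbit of patterns at a time, gives an isomorphism of complexes
\[\Omega(\gr)\cong\Div(\Omega W)\otimes\Omega(A/I).\]

Let $\cC\subset\Omega W$ be the subcomplex that agrees with $\Omega W$ in positive degrees and in which $\cC^0$ is the image of the symmetric forms in $I$. Put $\cK=\Div\cC\otimes\Omega(A/I)$. The two lemmas above have the following consequences, each valid after an enlargement.
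\begin{itemize}
\item[(A)] The image in $\gr$ of a $2$-form in $F^\lambda(I)$, which we call its \emph{leading term}, lies in $\cK$.
\item[(B)] Each element of $\cK^1$ of weight $\lambda$ is the leading term of a $1$-form in $F^\lambda$.
\end{itemize}
Indeed, (A) is Lemma \ref{tame} with $a=m-2$. For (B), we lift the coefficient and any factor in $\cC^1$ by Lemma \ref{lift}.

If $p=2$ and $q\in A_e$ is symmetric, let $\gamma(q)=(dq)^{[2]}$ be the closed $2$-form
\[\gamma(q)(x_1,\dots,x_{2e-2};h,h')=\sum_{|B|=e-1}q(x_B,h)\,q(x_{B^c},h').\]
It satisfies $\gamma(q+q')=\gamma(q)+\gamma(q')+d(q\,dq')$. Whenever $p$ is odd, or the number of slots under discussion is odd, we understand that $q=0$ and $\gamma(q)=0$.

\begin{lemma}\label{cohomology}
On $m$ slots and in weights greater than $N-m$, the group $H^2(\cK)$ vanishes except in weight $2N-m$. There, the kernel of the natural map to $H^1(\cC)\otimes H^1(\cC)$ consists of the classes $\gamma(q)$ with $q\in\cC^0$. If $p=2$, then $q\mapsto\gamma(q)$ embeds $\cC^0$ in $H^2(\cK)$, and $q\otimes\tau\mapsto\gamma(q)\tau$ embeds $\cC^0\otimes H^1(\cC)$ in $H^3(\cK)$.
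\end{lemma}

\begin{proof}
We have $H^0(\cC)=0$. Split $\cC$ into its cohomology and two-term complexes $y\mapsto dy$. If $p=2$, then $d(y^{[i]}(dy)^{[j]})=(j+1)y^{[i-1]}(dy)^{[j+1]}$, so the divided power algebra of such a pair has cohomology with basis $(dy)^{[2j]}$, $j\ge0$. If $p$ is odd, then it has no cohomology in degrees below $2p-1$ apart from the constants. Apart from the constants, $\Omega(A/I)$ has no cohomology in degrees $0$ and $1$. Now apply the K\"unneth formula. A term of weight greater than $N-m$ has at least two factors, or else a factor and a non-constant coefficient. Weight $2N-m$ corresponds to two factors and a constant coefficient.
\end{proof}

\begin{theorem}\label{poincare}
Every ideal $I$ has an enlargement $I'$ such that each closed $2$-form $\xi\in(\m I)_m$ can be written as $d\eta+\gamma(q)$, where $\eta\in\m I'$ is a $1$-form and $q\in I'$ is symmetric. If $\xi\in F^{2N-m+1}(I)$, then we can take $q=0$.
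\end{theorem}

\begin{proof}
We use induction on $m$, and we enlarge $I$ a bounded number of times without renaming it. Suppose that $\lambda>N-m$ and $\lambda\ne2N-m$, and that a $2$-form $\xi\in F^\lambda$ has $d\xi\in F^{\lambda+1}$. By (A), Lemma \ref{cohomology} and (B), there is a $1$-form $\eta\in F^\lambda$ with $\xi-d\eta\in F^{\lambda+1}$. This proves the last assertion, and reduces us to the case $\xi\in F^{2N-m}$. It remains to show that the class of the leading term of $\xi$ in $H^1(\cC)\otimes H^1(\cC)$ vanishes after an enlargement.

By Lemma \ref{lift}, we can represent a basis of the cocycles in $\cC^1$ on fewer than $m$ slots by $1$-forms $\tau_l\in I$ with $d\tau_l\in\m I$. By induction we may assume that $d\tau_l=\gamma(q_l)$. If $p$ is odd, then the $\tau_l$ are symmetric, their classes in $H^1(\cC)$ vanish, and we are done. So let $p=2$. After subtracting some $d\eta+\gamma(q)$, we have
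\[\xi=\sum_{l<l'}c_{ll'}\tau_l\tau_{l'}+\sum_lc_{ll}\tau_l^{[2]}+\xi',\]
where $(c_{ll'})$ is a symmetric matrix and $\xi'\in F^{2N-m+1}$. Since $\xi$ is closed,
\[d\xi'=\sum_{l,l'}c_{ll'}\gamma(q_l)\tau_{l'}\in F^{3N-m}.\]
By the first paragraph we may assume that $\xi'\in F^{3N-m}$. By (A), the leading term of the right-hand side is then a coboundary in $\cK$. By Lemma \ref{cohomology},
\[\sum_{l,l'}c_{ll'}[q_l]\otimes[\tau_{l'}]=0\quad\text{in }\cC^0\otimes H^1(\cC).\]

Suppose that $\sum a_l[q_l]=0$, that is, $\sum a_lq_l\in\m I$. Then $\gamma(\sum a_lq_l)$ is covered by the last assertion of the theorem. So after one more enlargement, the same for all $(a_l)$, the form $\sum a_l\tau_l$ is congruent modulo $\m I$ to a symmetric form, and $\sum a_l[\tau_l]=0$. It follows that $\sum c_{ll'}[\tau_l]\otimes[\tau_{l'}]=0$ after this enlargement, as required.
\end{proof}

Call a $2$-form \emph{trivial} if it is $d\eta$ for some $1$-form $\eta\sim0$.

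\begin{corollary}\label{symmetrize}
\begin{enumerate}
\item If $\sigma T\sim T$ for all $\sigma\in S_m$, then there are a $1$-form $\alpha\sim T$ and a symmetric form $q$ with $d\alpha=\gamma(q)$. If $q\sim0$, then $T\sim S$ for some symmetric form $S$.
\item $\gamma(q)$ is trivial if and only if $q\sim0$.
\item Let $\Xi(h)$ be a closed $2$-form that depends linearly on $h\in V$, and suppose that $\Xi\sim0$ as a form in all its variables. Then $\Xi(h)$ is trivial for all $h$ in a subspace of small codimension.
\end{enumerate}
\end{corollary}

\begin{proof}
We start with (2). If $q\in\m I$, then $\gamma(q)\in F^{2N-m+1}(I)$ and Theorem \ref{poincare} applies. Conversely, if $\gamma(q)=d\eta$ with $\eta\sim0$, choose $I$ with $q\in I$ and $\eta\in F^{2N-m}(I)$. By Lemma \ref{tame} we may assume that the leading term of $\eta$ lies in $\cK$. Lemma \ref{cohomology} then gives $q\in\m I$.

For (1), use Lemma \ref{lift} with $\Gamma=S_{m-1}$, then Theorem \ref{poincare}, and then (2). For (3), all the $\Xi(h)$ lie in one ideal $I$, so they lie in $\m I$ for $h$ in a subspace of small codimension. Modulo trivial forms each of these is some $\gamma(q)$ with $q\in I'$. Finally, $\gamma(q)$ modulo trivial forms depends linearly on the image of $q$ in $I'/\m I'$, which has small dimension.
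\end{proof}

In particular, if $p$ or $m$ is odd, then an approximately symmetric form is close to a symmetric one, with a linear bound.

\section{Integrating the forms that come from functions}

For a polynomial $P$ of degree at most $k$, let $\nabla^kP(h)=\Delta_{h_1}\cdots\Delta_{h_k}P$. This is a symmetric multilinear form with values in $\frac1p\mathbb Z/\mathbb Z$, which we identify with $\F_p$. We call such forms \emph{integrable}. If $T$ is symmetric in its first $p$ variables, then $\theta T(u,z)=T(u,\dots,u,z)$, with $u$ repeated $p$ times, is again multilinear. We need two known facts. By \cite{Tid}, a symmetric $k$-linear form $T$ is integrable if and only if $k\le p$ or $\theta T$ is symmetric. By \cite{TZ2}, for $j\ge1$ every polynomial of degree at most $j$ is $pP$ for some $P$ of degree at most $j+p-1$. For any $P$ of degree at most $j+p-1$, the polynomial $pP$ has degree at most $j$, and $\nabla^j(pP)=-\theta\nabla^{j+p-1}P$.

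\subsection{Repeated variables}

\begin{lemma}\label{roots}
Let $T(x_1,\dots,x_m,h)$ be multilinear and symmetric in the $x_i$, where $m>p$. In this lemma, ``integrable'' means integrable for each fixed $h$.
\begin{enumerate}
\item If $\theta T\sim R$ with $R$ integrable, then $T\sim S$ with $S$ integrable.
\item The same conclusion holds if $\theta T$ changes by small rank when its first two variables are interchanged.
\end{enumerate}
Part (1) also holds when there is no variable $h$, and so does (2) if $p$ is odd.
\end{lemma}

\begin{proof}
By Corollary \ref{basic}(3), $\theta$ preserves smallness of rank provided that some variable is not repeated.

For (1), we subtract an integrable form and assume that $R=0$. Consider the coefficients of $T$ in the variables $x_i$. If the index $v$ occurs $n_v$ times in a tuple, define its \emph{level} to be $\sum_v\lfloor n_v/p\rfloor$. Let $j$ be the greatest level of a non-zero coefficient. If $j=0$, then $\theta T=0$ and $T$ is integrable. Otherwise, take $j$ disjoint $p$-subsets of $[m]$, and keep only the coefficients whose indices are constant on each of them. The resulting form is obtained by applying $\theta$ to each of the $j$ sets and substituting coordinatewise products. So it has small rank, because $\theta T\sim0$. Let $T'$ be the sum of these forms over all unordered choices of the sets. Then $T'$ is symmetric and $T'\sim0$, so $\theta T'\sim0$. A coefficient of level $j$ is counted
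\[\prod_v\binom{n_v}{pj_v}\frac{(pj_v)!}{p!^{j_v}j_v!}\equiv1\pmod p\]
times, where $j_v=\lfloor n_v/p\rfloor$. So we can replace $T$ by $T-T'$ and use induction on $j$.

For (2), $\theta T\sim R$ for some $R$ that is symmetric in its $m-p+1$ variables other than $h$. This follows from Lemma \ref{lift} if $h$ is present, and from Corollary \ref{symmetrize}(1) if $p$ is odd. If $m<2p$, then $R$ is integrable. Otherwise $\theta R(u,v,z)\sim T(u,\dots,u,v,\dots,v,z)$, with $u$ and $v$ each repeated $p$ times, and the latter is symmetric in $u$ and $v$. So by induction $R$ is within small rank of an integrable form. Now apply (1).
\end{proof}

\subsection{Admissible forms}

For a bounded function $f$ and a $k$-linear form $T$, put
\[\langle f,T\rangle=\E_{x,h}\partial_{h_1}\cdots\partial_{h_k}f(x)\,\omega^{-T(h)}.\]
This is the $2^k$th power of the box norm of $f(h_1+\dots+h_k)\omega^{-T(h)}$, so it is non-negative. It is wide if and only if that function has wide correlation with a product of bounded functions each of which misses one of the variables. Call $T$ \emph{admissible} if $\langle f,T\rangle$ is wide for some bounded $f$. If $T$ is admissible, then so is $T(\cdot,z)$ for a wide set of values $z$ of any proper subset of its variables.

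\begin{lemma}\label{admissible}
Suppose that $\langle f,T\rangle$ is wide. Then $\langle f,T'\rangle$ is wide whenever $T'\sim T$, and $\sigma T\sim T$ for all $\sigma\in S_k$.
\end{lemma}

\begin{proof}
For the first assertion, expand $\omega^{T-T'}$ as a Fourier series in the factors of a shortest decomposition. The second is the symmetry argument of \cite{GT,Sam}. By Corollary \ref{basic}(1) we may take $k=2$. Then $\E\,b_1(u)b_2(v)f(u+v)\omega^{-T(u,v)}$ is wide for some bounded $b_1$ and $b_2$. Duplicate $v$ by Cauchy--Schwarz, substitute $u=z-v-v'$ and fix $z$. This shows that $\omega^{T(v,v')-T(v',v)}$ has wide correlation with a product $b(v)b'(v')$, so the bilinear form in the exponent has small rank.
\end{proof}

The next lemma is Gowers's argument from \cite{Gow}.

\begin{lemma}\label{quadruples}
Suppose that $\partial_hf$ has wide correlation with $e(Q_h)$ for all $h$ in a wide set $\cH$. Then there is a wide set of $(h,a,b)$ such that $h,h+a,h+b,h+a+b\in\cH$ and
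\[\E_xe\bigl(Q_h(x+b)-Q_{h+a}(x+b)-Q_{h+b}(x)+Q_{h+a+b}(x)\bigr)\]
is wide.
\end{lemma}

\begin{proof}
For some bounded $c$ supported on $\cH$, the function $c(y-x)e(Q_{y-x}(x))$ has wide correlation with $f(y)\overline{f(x)}$. So it has wide box norm, which we expand.
\end{proof}

We shall combine this with the fact that if $\deg R\le j$ and $\E\,e(R)$ is wide, then $\nabla^jR\sim0$. That follows from the inequality $|\E\,e(R)|\le\|e(R)\|_{U^j}$ and Theorem \ref{cy}.

For the rest of this section we assume Theorem \ref{main} for the norms $U^j$ with $j\le k$.

\begin{lemma}\label{diagonal}
Let $T$ be a symmetric admissible $m$-linear form, where $p<m\le k$. Then $\theta T$ changes by small rank when its first two variables are interchanged. If $p=2$, then $\theta T+T(\cdot,c)$ is admissible for some $c\in V$.
\end{lemma}

\begin{proof}
If $p=2$, put $h_2=h_1+c$ in the formula for $\langle f,T\rangle$ and fix $x$ and $c$. The phase becomes $\theta T+T(\cdot,c)$. Each copy of $f$ either misses a variable or is a function of $h_1+h_3+\dots+h_m$. So this form is admissible, and Lemma \ref{admissible} gives the first assertion too.

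Now let $p$ be odd. By Corollary \ref{basic}(1) we may assume that $m=p+1$. Put $h_i=u+c_i$ for $i\le p$ and $h_{p+1}=v$, and fix $x$ and the $c_i$. The phase is $\theta T(u,v)$ plus terms $T'(u,\dots,u,v)$ with $T'$ symmetric in at most $p$ variables. Each such term is $\Delta_u^j\Delta_vP(0)$ for some polynomial $P$. It follows that
\[\E_{u,v}\,\omega^{-\theta T(u,v)}\prod_\ell g_\ell(\ell(u,v))\]
is wide for some bounded functions $g_\ell$, where $\ell$ runs over the $p+1$ maps $u$ and $v+iu$, $i\in\F_p$.

Since $p\ge3$, applying Cauchy--Schwarz $p$ times bounds this average by $\|g_\ell\|_{U^p}$ for each $\ell$. Write the average as the inner product of $g_\ell$ with a bounded function $g$. It remains wide when $g_\ell$ is replaced by $g$, so $\|g\|_{U^p}$ is wide. By the inverse theorem for $U^p$, we may therefore replace the functions $g_\ell$, one at a time, by phases $\omega^{P_\ell}$ with $P_\ell$ a classical polynomial of degree less than $p$. Thus $\E\,\omega^R$ is wide, where $R=-\theta T+\sum_\ell P_\ell\circ\ell$.

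Suppose that the greatest degree $j$ of the $P_\ell$ is at least $3$. Then $\sum_\ell\ell^{\otimes j}\otimes\nabla^jP_\ell\sim0$. Subtracting an exact solution of this fixed system of linear equations, which does not change $R$, we may assume that each $\nabla^jP_\ell\sim0$. As $j<p$, each $P_\ell$ is then a function of a small number of polynomials of lower degree, and a Fourier expansion lets us decrease $j$. When $j\le2$, we have $\nabla^2R\sim0$. Evaluating this at $(u,0)$ and $(0,v)$ shows that $\theta T$ is within small rank of a symmetric form.
\end{proof}

\subsection{The obstruction in characteristic two}

\begin{lemma}\label{two}
Let $p=2$, let $k\ge4$ be even, and let $T\in A_k$ be an admissible $1$-form with $dT=\gamma(q)$. Then $q\sim0$.
\end{lemma}

\begin{proof}
Let $\langle f,T\rangle$ be wide. We write $e_i$ for the basis vectors of $V$, $a\circ b$ for the coordinatewise product, and $x$ for $(x_1,\dots,x_{k-2})$.

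The form $T(\cdot\,;h)$ is symmetric, and it is admissible for a wide set of $h$. By Lemma \ref{diagonal}, Corollary \ref{basic}(1) and Lemma \ref{roots}(2), there is $T_1\sim T$ with $T_1(\cdot\,;e_i)=\nabla^{k-1}P_i$ for some polynomials $P_i$. Put $P_h=\sum_ih_iP_i$, with $h_i\in\{0,1\}$. Then $\E_h\|\partial_hf\cdot e(-P_h)\|_{U^{k-1}}^{2^{k-1}}=\langle f,T_1\rangle$ is wide. So for a wide set of $h$, the function $\partial_hf$ has wide correlation with $e(P_h+E_h)$, where $\deg E_h\le k-2$. Let $\phi(h)=\nabla^{k-2}E_h$, which is a symmetric form.

Apply Lemma \ref{quadruples}. Since $P_h-P_{h+a}-P_{h+b}+P_{h+a+b}=\sum_i\pm2a_ib_iP_i$, the polynomial that appears there has degree at most $k-2$. Taking $\nabla^{k-2}$, we find that for a wide set of $(h,a,b)$,
\begin{equation}\label{second}
\Delta_a\Delta_b\phi(h)(x)+T_1(x,b;a)+T_1(x_1,x;a\circ b)\sim0
\end{equation}
as a form in $x$.

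We now write down an explicit solution of \eqref{second}. Put $\beta_a=q(\cdot,a)$ and
\[U(a,b)(x)=T(x,b;a)+\sum_{B\ni k-2}\beta_a(x_B)\beta_b(x_{B^c}),\qquad\psi(h)=\sum_{i<j}h_ih_jU(e_i,e_j).\]
The equation $dT=\gamma(q)$ says that $U(a,b)=U(b,a)$. So $U(a,a)$ is linear in $a$, and $\Delta_a\Delta_b\psi=U(a,b)+U(a\circ b,a\circ b)$. In the variables $x$, the form $U(a,b)$ is a $1$-form with $dU(a,b)=d\beta_a\,d\beta_b$. Hence $\psi(h)$ is a $1$-form and
\begin{equation}\label{dpsi}
d\psi(h)=\gamma(\beta_h)+\sum_ih_i\gamma(\beta_{e_i}).
\end{equation}
Let $x'=(x_1,\dots,x_{k-3})$. By Lemma \ref{admissible} and the integrability of $T_1(\cdot\,;x_{k-2})$, consecutive terms of the sequence
\[U(a,a)(x),\quad T_1(x',a,a;x_{k-2}),\quad T_1(x_1,x',a;x_{k-2}),\quad T_1(x_1,x;a)\]
differ by forms of small rank in which variables other than $x_{k-2}$ have been set equal. By Corollary \ref{basic}(3), the first and last terms differ by a multilinear form of small rank. Therefore $\Delta_a\Delta_b\psi(x)\sim T_1(x,b;a)+T_1(x_1,x;a\circ b)$ as forms in $(x,a,b)$.

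Fix $h$ in \eqref{second}. In a shortest decomposition of the last difference, make the factors that do not involve $x$ constant by passing to a wide subset of the pairs $(a,b)$. On this subset, $(\phi+\psi)(h+a+b)$ is within small rank of a function of $a$ plus a function of $b$. By Theorem \ref{stability}, there are a linear map $L$ and a wide set $\cH$ on which $\phi+\psi+L$ is constant up to small rank. As $\phi$ has symmetric values, the form
\[\chi=\psi(h)+\psi(h')+L(h+h')\]
is within small rank of a symmetric form for all $h,h'\in\cH$.

By Corollary \ref{basic}(1), $L$ is invariant under permutations of $x'$ up to small rank, as a form in $(x,h)$. By Lemma \ref{lift} we may assume that it is exactly invariant, after restricting $\cH$ to a coset of a subspace of small codimension. Then $\chi$ is a $1$-form and $d\chi$ is trivial. By \eqref{dpsi}, $\gamma(\beta_{h+h'})+\Xi(h+h')$ is trivial, where $\Xi(h)=dL(h)+\sum_ih_i\gamma(\beta_{e_i})$ is closed and linear in $h$. In particular $\Xi(h+h')\sim0$, so $\Xi\sim0$ by Corollary \ref{basic}(1). Corollary \ref{symmetrize}(3) now shows that $\gamma(\beta_a)$ is trivial for a wide set of $a$. For these $a$ we have $q(\cdot,a)\sim0$ by Corollary \ref{symmetrize}(2). Hence $q\sim0$.
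\end{proof}

\section{Putting everything together}

\begin{lemma}\label{integrable}
Assume Theorem \ref{main} for the norms $U^j$ with $j\le k$. Then every admissible $k$-linear form $T$ is within small rank of an integrable form.
\end{lemma}

\begin{proof}
Use induction on $k$. By Lemma \ref{admissible}, we are free to change $T$ by small rank, and by Corollary \ref{symmetrize}(1) we may assume that it is a $1$-form with $dT=\gamma(q)$. Here $q=0$ unless $p=2$ and $k$ is even. If $k=2$, then $q(h)^2=dT(h,h)=0$. If $k\ge4$, then $q\sim0$ by Lemma \ref{two}. So we may assume that $T$ is symmetric.

If $k\le p$, then $T$ is integrable. If $p$ is odd and $k>p$, then Lemmas \ref{diagonal} and \ref{roots}(2) finish the proof. So let $p=2$ and $k\ge3$. There is $T_1\sim T$ such that $T_1(\cdot,c)$ is integrable for all $c$. For $k=3$ we take $T_1=T$, and for $k\ge4$ we argue as at the start of the proof of Lemma \ref{two}. By Corollary \ref{basic}(1), $T(\cdot,c)\sim T_1(\cdot,c)$ for all $c$ in a subspace of small codimension. Compose $T$ in every variable with a projection to this subspace. This changes $T$ by small rank and keeps it symmetric, and now every $T(\cdot,c)$ is within small rank of an integrable form. By Lemma \ref{diagonal} and induction, so is $\theta T+T(\cdot,c)$ for some $c$. Hence so is $\theta T$, and Lemma \ref{roots}(1) applies.
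\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $k=1$ follows from Parseval's identity. Let $k\ge2$ and assume the theorem for the norms $U^j$ with $j\le k$. Suppose that there is no suitable $C$ for $U^{k+1}$, and take an ultraproduct of counterexamples, with $s=\lceil\log_p(1/c)\rceil$. We obtain a bounded $f$ such that $\|f\|_{U^{k+1}}$ is wide, but $f$ has wide correlation with no polynomial phase of degree at most $k$.

For a wide set of $h$, the norm $\|\partial_hf\|_{U^k}$ is wide, so $\partial_hf$ has wide correlation with some $e(Q_h)$ with $\deg Q_h\le k-1$. Put $\phi(h)=\nabla^{k-1}Q_h$, so that $\langle\partial_hf,\phi(h)\rangle$ is wide. By Lemma \ref{quadruples}, $\Delta_a\Delta_b\phi(h)\sim0$ for a wide set of $(h,a,b)$. Fix $h$ and apply Theorem \ref{stability}. We obtain a $k$-linear form $T$ and a $(k-1)$-linear form $T_0$ such that $\phi(h)\sim T(\cdot,h)+T_0$ for a wide set of $h$.

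By Lemma \ref{admissible} and positivity, $\E_h\langle\partial_hf,T(\cdot,h)+T_0\rangle$ is wide. Since $T_0$ misses the variable $h$, it follows that $\langle f,T\rangle$ is wide. By Lemma \ref{integrable}, $T\sim\nabla^kP$ for some polynomial $P$ of degree at most $k$. So by Lemma \ref{admissible},
\[\|fe(-P)\|_{U^k}^{2^k}=\langle f,\nabla^kP\rangle\]
is wide. By the inductive hypothesis, $fe(-P)$ has wide correlation with a polynomial phase of degree at most $k-1$. This is a contradiction.
\end{proof}

\section{Concluding remarks}

The ultraproduct serves only to organize the constants, but as written the proof gives no value for the exponent $C(p,k)$. It would be interesting to know how slowly $C$ can grow with $k$.

Theorem \ref{poincare} accounts for the special role of $\F_2$. Only there can an approximately symmetric form fail to be close to a symmetric one, as in Mili\'cevi\'c's example \cite{Mil1}. The failure is measured by a single symmetric form $q$ in half as many variables.

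Jamneshan, Shalom and Tao \cite{JST} have proved a qualitative inverse theorem with polynomial phases for all Abelian groups of bounded exponent, and Marton's conjecture is known for these groups \cite{GGMT2}. It is natural to expect Theorem \ref{main} to extend to them. Our arguments use in many places that the ground ring is a field, so they do not give this.

\end{document}
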